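\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corol}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\EExt}{\mathscr{E}xt}
\newcommand{\HHom}{\mathscr{H}om}
\newcommand{\p}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fo}{\mathfrak{o}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{section}

\begin{document}

\title{Extension of vector bundles across a divisor}
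\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Extension of vector bundles. Elementary transformations.
Locally free limits. Free summands.}
\subjclass[2020]{Primary 14J60. Secondary 14D20, 14C35, 13C10.}

\begin{abstract}
Let $X$ be a smooth quasi-projective variety over an infinite field. We
prove that a vector bundle of rank $r$ on the complement of a divisor
extends as a vector bundle outside a subset of codimension at least
$r+1$, hence to all of $X$ if $r\geq\dim(X)$. This bound is optimal for
every $r\geq 2$.

As an application, in a smooth projective family over a curve, every
bundle whose rank exceeds the dimension of the fibres has a locally free
limit.
\end{abstract}

\maketitle

\section{Introduction}

A vector bundle $E$ on a dense open subset $U$ of a smooth variety $X$ is
said to \emph{extend} if it is the restriction of a vector bundle on $X$.
A line bundle always extends. In higher rank, $E$ is the restriction of a
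reflexive sheaf, and such a sheaf is locally free outside a subset of
codimension at least $3$, see \cite[Corollary 1.4]{hartshorne}. This
settles the extension problem for curves and surfaces.

In higher dimension the problem splits into two cases. If $X\setminus U$
has codimension at least $2$, the reflexive extension is unique and the
question is local. It leads to the study of bundles on punctured spectra,
see \cite{horrocks}. There are non-extendable bundles of every rank
$r\geq2$ already on $\mathbb{A}^3\setminus\{0\}$, see \cite{serre:prol}.

If $X\setminus U$ is a divisor $D$, then $E$ has infinitely many
reflexive extensions, and one has to decide whether one of them is
locally free. This is the situation met when one compactifies an affine
variety, or takes the limit of a family of bundles. When $X$ is affine
and the rank exceeds $\dim(X)$, a positive answer follows from the
splitting theorem of Serre and the cancellation theorem of Bass, see
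\cite{serre:proj}, \cite{bass}. Both theorems fail on projective
varieties.

For a general $X$, the available results change the question. The bundle
$E$ extends to a blow-up of $X$, by flattening, see
\cite{raynaud-gruson}. A family of semistable bundles has a semistable
limit, but this is only a torsion-free sheaf, see \cite{langton}.
Finally, even when $X$ is singular, $E$ extends as a perfect complex if
and only if its class in $K_0$ does, see \cite{thomason}. For bundles on
$X$ itself, we know of no general result beyond the codimension $3$ given
by reflexive sheaves.

\vspace{0.2cm}

In this paper we determine, in every rank, up to which codimension a
bundle can be extended across a divisor. Theorems \ref{thm:main} and
\ref{thm:sharp} give the following answer.

\begin{thm*}
Let $X$ be a smooth quasi-projective variety of dimension $n$ over an
infinite field, $D\subset X$ a divisor, and $E$ a vector bundle of rank
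$r$ on $X\setminus D$.
\begin{enumerate}[i)]
\item There is a closed subset $Z\subset D$, of codimension at least
$r+1$ in $X$, such that $E$ extends to $X\setminus Z$. In particular $E$
extends to $X$ if $r\geq n$.
\item For all $2\leq r<n$ there are examples, with $X$ projective over
$\C$, where $Z$ cannot be taken empty or of codimension greater than
$r+1$.
\end{enumerate}
\end{thm*}

No assumption is made on the singularities or on the positivity of $D$.
We prove the first part also over a discrete valuation ring with infinite
residue field, and for singular $X$, where the only additional condition
is that the class of $E$ come from $K_0(X)$. Thus, in rank at least $n$,
the criterion of Thomason and Trobaugh holds for vector bundles on the
complement of a Cartier divisor. We do not treat finite fields, and the
proof gives no control on the Chern classes or on the stability of the
extension.

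The proof starts from an extension of projective dimension at most $1$,
which may have torsion, and improves it by elementary transformations
along multiples of $D$. Taking the kernel of a general surjection onto a
line bundle on $kD$ removes one generator from the sheaf $\EExt^1$ that
measures the singularities. However such a surjection need not exist,
because a singular stalk may have no free summand. The main point is that
transformations in the opposite direction create enough free summands,
without making the singularities worse at a given generic point.

Elementary transformations of bundles go back to Maruyama, see
\cite{maruyama}. Our use of general sections and free summands is in the
tradition of \cite{serre:proj}, \cite{eisenbud-evans}, \cite{bruns}. The
idea of pushing the singular locus of a sheaf into higher codimension by
kernels of general maps appears in de Jong's proof of Gabber's theorem
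\cite{dejong}. There the rank grows at each step, while here the
restriction to $X\setminus D$ has to stay fixed. The examples combine
Schwarzenberger's congruences \cite{schwarzenberger} with Koll\'ar's
construction of hypersurfaces whose curves have divisible degree
\cite{kollar}. Complements of such hypersurfaces were used in a related
way in \cite{asok-fasel-hopkins}.

Section \ref{sec:prel} collects what we need on general sections, free
summands and perfect complexes. The extension theorem is proved in
Section \ref{sec:main}, and its optimality in Section \ref{sec:sharp}. In
Section \ref{sec:apps} we apply it to limits of vector bundles, and we
characterize the open subsets from which all bundles of large rank
extend.

\section{Preliminaries}\label{sec:prel}

Throughout the paper, $A$ is an infinite field or a discrete valuation
ring with infinite residue field, and $X$ is a quasi-projective scheme
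over $A$ with an ample line bundle $\OO_X(1)$. We write $\kappa(x)$ for
the residue field of a point $x$, not necessarily closed. Given a
coherent sheaf $F$ and a section $e$, we write $F_x$ for the stalk,
$F(x)=F_x\otimes\kappa(x)$ for the fibre, and $e(x)$ for the image of $e$
in the fibre. Twists by $\OO_X(m)$ are denoted by $F(m)$.

\subsection{Dimension and general sections}

For a point $x\in X$ lying over the prime ideal $\fp$ of $A$, we set:
\[
d(x)=\trdeg\big(\kappa(x)/\kappa(\fp)\big)+\dim(A/\fp).
\]
If $A$ is a field, this is the dimension of the closure of $x$. In all
cases $d$ decreases strictly under proper specialization, see
\cite[Tag 02JW]{stacks}. For a subset $Y\subset X$ we let $d(Y)$ be the
maximum of $d$ on $Y$, with $d(\emptyset)=-\infty$.

We say that a property holds for \emph{general} $a\in A^N$ if there are
non-empty open subsets $\Omega_\fp\subset\mathbb{A}^N_{\kappa(\fp)}$, one
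for each prime $\fp$ of $A$, such that it holds whenever $a$ maps into
every $\Omega_\fp$. Finitely many such conditions can be met at once.
Indeed the residue field is infinite and, if $A$ is not a field, each
residue class in $A^N$ is Zariski dense in the affine space over the
fraction field. Given sections $e_1,\ldots,e_N$ generating a sheaf, a
\emph{general section} is $\sum a_ie_i$ for general $a$.

\begin{lem}\label{lem:general}
\begin{enumerate}[i)]
\item Let $Y\subset X$ be a reduced locally closed subscheme, and let
$v_1,\ldots,v_N$ generate $\OO_Y^j$. For general $a$, the section
$\sum a_iv_i$ is non-zero at every $y\in Y$ with $d(y)>d(Y)-j$.
\item Let $x\in X$, and let $v_1,\ldots,v_N$ be elements of a
$\kappa(x)$-vector space, not all zero. For general $a$ we have
$\sum a_iv_i\neq0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $Y_\fp$ be a fibre of $Y\to\Spec(A)$. The pairs $(y,a)$ in
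$Y_\fp\times\mathbb{A}^N_{\kappa(\fp)}$ with $\sum a_iv_i(y)=0$ form a
vector bundle of rank $N-j$ over $Y_\fp$. So the general fibre of its
projection to $\mathbb{A}^N_{\kappa(\fp)}$ is empty or has dimension at
most $\dim(Y_\fp)-j$. This proves the first statement. In the second one,
if $x$ lies over $\fp$, the solutions of $\sum a_iv_i=0$ form a proper
linear subspace of $\kappa(\fp)^N$.
\end{proof}

\subsection{Free summands}

Let $(R,\fm,\kappa)$ be a noetherian local ring and $M$ a finite
$R$-module. The \emph{order ideal} of $e\in M$ is:
\[
\fo(e)=\{\lambda(e)\mid\lambda\in\Hom_R(M,R)\}.
\]
Its formation commutes with localization. The element $e$ is
\emph{unimodular} if $\fo(e)=R$, that is, if it generates a free summand
of rank $1$. The \emph{free rank} of $M$ is the largest rank of a free
summand. It is the rank of the pairing between $M\otimes\kappa$ and
$\Hom_R(M,R)\otimes\kappa$, so it is additive on direct sums.

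For a coherent sheaf $F$, we denote by $\varphi_F(x)$ the free rank of
$F_x$. A splitting of a stalk spreads to a neighbourhood, so the sets
$\{\varphi_F\leq j\}$ are closed.

\begin{lem}\label{lem:unimodular}
Let $F$ be a coherent sheaf on an open subset $W$ of $X$, generated by
sections $e_1,\ldots,e_N$. Let $Y\subset W$ be a locally closed subset on
which $\varphi_F$ has constant value $j$. Then a general section of $F$
is unimodular at every $y\in Y$ with $d(y)>d(Y)-j$.
\end{lem}

\begin{proof}
Cover $Y$ by finitely many open sets on which $F$ surjects onto $\OO^j$.
A section is unimodular wherever its image in $\OO^j$ does not vanish, so
Lemma \ref{lem:general} applies.
\end{proof}

\subsection{Perfect complexes}

Since $X$ has an ample line bundle, every coherent sheaf on $X$ is a
quotient of a vector bundle, and every perfect complex is
quasi-isomorphic to a bounded complex of vector bundles, see
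\cite[Proposition 2.3.1]{thomason}. We will use the following result.

\begin{prop}[Thomason--Trobaugh, {\cite[Key Proposition 5.2.2]{thomason}}]
\label{prop:TT}
Let $U\subset X$ be open. A perfect complex on $U$ is isomorphic in the
derived category to the restriction of a perfect complex on $X$ if and
only if its class lies in the image of $K_0(X)\to K_0(U)$.
\end{prop}

If $X$ is regular, every vector bundle on $U$ satisfies these conditions,
because any coherent extension of it is a perfect complex.

\section{Extension in codimension up to the rank}\label{sec:main}

In this section $D\subset X$ is an effective Cartier divisor, defined by
the section $s$ of $\OO_X(D)$, and $U=X\setminus D$. We use the same
letter $s$ for a local equation of $D$. We set $n=d(X)$, and we prove the
following result.

\begin{thm}\label{thm:main}
Let $E$ be a vector bundle of rank $r\geq1$ on $U$ whose class lies in
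the image of $K_0(X)\to K_0(U)$. Then there is a closed subset
$Z\subset D$, with $d(Z)\leq n-r-1$, such that $E$ extends to a vector
bundle on $X\setminus Z$. In particular, if $r\geq n$ then $E$ extends to
$X$.
\end{thm}

It is convenient to shift the function $d$ and to work with:
\[
\delta(x)=d(x)+r-n.
\]
Lemmas \ref{lem:general} and \ref{lem:unimodular} hold with $\delta$ in
place of $d$. Since $D$ contains no generic point of $X$, we have:
\begin{equation}\label{eq:delta}
\delta(X)=r,\qquad\delta(D)\leq r-1.
\end{equation}
The condition required of $Z$ becomes $\delta(Z)<0$.

\subsection{Extensions of projective dimension one}

\begin{dfn}
A \emph{model} of $E$ is a coherent sheaf $F$ on an open subset
$X'\supset U$, with $\delta(X\setminus X')<0$, such that $F|_U\cong E$
and all stalks of $F$ have projective dimension at most $1$.
\end{dfn}

Let $F$ be a model, $x\in X'$ and $R=\OO_{X,x}$. As $R[1/s]\neq0$, the
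minimal resolution of $F_x$ has the form:
\[
0\to R^{g}\to R^{g+r}\to F_x\to0.
\]
We set $\gamma_F(x)=g$. This number vanishes if and only if $F_x$ is
free, and:
\begin{equation}\label{eq:gamma}
\gamma_F(x)=\dim F(x)-r=\dim\big(\Ext^1_R(F_x,R)\otimes\kappa(x)\big).
\end{equation}
Note also that $\varphi_F(x)\leq r$. The singularities that we have to
remove form the set:
\[
\Sigma(F)=\{x\in X\mid\delta(x)\geq0,\ \gamma_F(x)>0\}.
\]
This is a closed subset of the noetherian space $\{\delta\geq0\}$, and it
is contained in $D$.

\begin{lem}\label{lem:model}
The bundle $E$ has a model defined on all of $X$.
\end{lem}

\begin{proof}
By Proposition \ref{prop:TT} there is a complex $P$ of vector bundles on
$X$, placed in degrees $[a,b]$, whose restriction to $U$ is
quasi-isomorphic to $E$. We claim that, if $b\geq1$, there is another
such complex placed in degrees $[\min(a,b-2),b-1]$.

Let $\alpha:P^{b-1}\to P^b$ be the last differential. Its cokernel is
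supported on $D$, so it is killed by some power $s^k$. Hence the sheaf:
\[
G=\{(p,q)\in P^b\oplus P^{b-1}(kD)\mid s^kp=\alpha(q)\}
\]
surjects onto $P^b$. Choose a vector bundle $V$ with a surjection
$V\to G$. Its two components define a morphism from the complex
$s^k:V(-kD)\to V$, placed in degrees $b-1$ and $b$, to $P$. This complex
is exact on $U$, so the cone of the morphism still restricts to $E$. The
last differential $P^{b-1}\oplus V\to P^b$ of the cone is surjective.
Replacing these two terms by the kernel, which is a vector bundle, we get
the claim.

Apply the claim repeatedly to $P^*$, which restricts to $E^*$, until it
lies in degrees $\leq1$. Dualizing back, we may assume $a\geq-1$. Now
apply the claim repeatedly to $P$. We reach a complex $P^{-1}\to P^0$.
Its differential is injective on $U$, hence on $X$ because $s$ is a
non-zero divisor. Its cokernel is a model.
\end{proof}

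\subsection{Creating free summands}

Let $F$ be a model on $X'$. Given a line bundle $L$ on $X'$, a morphism
$e:L\to F$ and an integer $k\geq1$, we define a sheaf $F'$ by the exact
sequence:
\begin{equation}\label{eq:up}
0\to L\xrightarrow{(e,\,s^k)}F\oplus L(kD)\to F'\to0.
\end{equation}
After trivializing $L$ near a point $x$, we regard $e$ as an element of
$F_x$.

\begin{lem}\label{lem:up}
The sheaf $F'$ is a model. Moreover, for $x\in D\cap X'$ and
$R=\OO_{X,x}$, we have:
\begin{enumerate}[i)]
\item if $e(x)\neq0$, then $\gamma_{F'}(x)=\gamma_F(x)$;
\item if $e$ is unimodular at $x$, then $F'_x\cong F_x$;
\item if $s^k\in\fo(e)\subset R$, then $F'_x\cong(F_x/Re)\oplus R$.
\end{enumerate}
\end{lem}

\begin{proof}
On $U$ the map $s^k$ is invertible, so $F'|_U\cong F|_U$. The bound on
the projective dimension follows from \eqref{eq:up}. We have
$F'_x=(F_x\oplus R)/R(e,s^k)$. If $e(x)\neq0$, then $F'(x)$ and $F(x)$
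have the same dimension, and \eqref{eq:gamma} gives i). If
$F_x=Re\oplus M$ with $Re$ free, then
$F'_x\cong R^2/R(1,s^k)\oplus M\cong R\oplus M$, which gives ii).
Finally, if $\lambda(e)=s^k$, the automorphism
$(v,t)\mapsto(v,t-\lambda(v))$ of $F_x\oplus R$ sends $(e,s^k)$ to
$(e,0)$. This gives iii).
\end{proof}

The next proposition is the heart of the argument.

\begin{prop}\label{prop:free}
Let $F$ be a model on $X'$, and let $\eta$ be the generic point of a
component of $\Sigma(F)$. Then there is a model $F'$ on $X'$ such that:
\begin{align}
&\Sigma(F')\subset\Sigma(F),\qquad\gamma_{F'}(\eta)=\gamma_F(\eta),
\label{eq:keep}\\
&\varphi_{F'}(x)>\delta(x),\qquad\mbox{for all $x\in D\cap X'$.}
\label{eq:enough}
\end{align}
\end{prop}

\begin{proof}
Call a point $x\in D\cap X'$ \emph{deficient} if
$\varphi_F(x)\leq\delta(x)$. Such a point lies in $\Sigma(F)$, by
\eqref{eq:delta}. If there is none, we take $F'=F$. Otherwise, let $b$ be
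the largest value of $\delta$ at a deficient point, so $0\leq b\leq r-1$.
By the definition of $b$ we have:
\begin{equation}\label{eq:onD}
\delta(y)\leq\max\{b,\varphi_F(y)-1\},\qquad\mbox{for $y\in D\cap X'$.}
\end{equation}
On $U$ we have $\delta\leq r=\varphi_F$. Therefore:
\begin{equation}\label{eq:onX}
\delta(y)\leq\max\{b,\varphi_F(y)\},\qquad\mbox{for $y\in X'$.}
\end{equation}

By \eqref{eq:onD}, we have $\delta\leq b$ on the closed subset
$D\cap\{\varphi_F\leq b\}$ of $X'$. The deficient points with $\delta=b$
are thus generic points of this subset, and there are finitely many of
them. Fix one of them, say $x$. We will construct a model $F'$ satisfying
\eqref{eq:keep} and:
\begin{equation}\label{eq:progress}
\varphi_{F'}(x)>\varphi_F(x),\qquad
\varphi_{F'}(y)\geq\varphi_F(y)\quad
\mbox{for $y\in D$ with $\delta(y)\geq b$.}
\end{equation}
This suffices. Indeed, by \eqref{eq:keep} the point $\eta$ is still the
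generic point of a component of $\Sigma(F')$, so the construction can be
repeated. After finitely many repetitions no deficient point with
$\delta\geq b$ is left, and we conclude by induction on $b$.

Set $f=\varphi_F(x)\leq b$ and $(R,\fm)=(\OO_{X,x},\fm_x)$. On an affine
neighbourhood $W$ of $x$ we write $F|_W=\OO_W^f\oplus M$. The module
$M_x$ is non-zero and has no free summand.

\begin{step}
Find $e_0\in M_x$ such that $e_0(x)\neq0$ and $\fo(e_0)$ is
$\fm$-primary.
\end{step}

Let $e_0$ be a general section of $M$ on $W$. Then $e_0(x)\neq0$ by Lemma
\ref{lem:general}. For $f\leq j\leq r$, consider
$W_j=W\cap\{\varphi_F=j\}$. On $W_j$ the free rank of $M$ is $j-f$, and
\eqref{eq:onX} gives:
\[
\delta(W_j)-(j-f)\leq\max\{b-(j-f),f\}\leq b.
\]
By Lemma \ref{lem:unimodular}, the section $e_0$ is unimodular at all
points of $W$ with $\delta>b$. These include all proper generizations of
$x$. So $\fo(e_0)$ lies in no prime ideal of $R$ other than $\fm$. It
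lies in $\fm$ because $M_x$ has no free summand.

\begin{step}
Choose a global section $e$ and an integer $k$ such that the model $F'$
of \eqref{eq:up} satisfies $\varphi_{F'}(x)>f$.
\end{step}

Set $\fo=\fo(e_0)$, and choose $k,N\geq1$ with $s^k\in\fo$ and
$\fm^N\subset\fm\fo$. Let $G\subset F$ be the kernel of the natural map:
\[
F\to i_*\big(F_x/(Re_0+\fm^NF_x)\big),
\]
where $i:\Spec(R)\to X'$ is the canonical morphism. The sheaf $G$ is
coherent, it agrees with $F$ outside the closure $\overline{\{x\}}$, and
$G_x=Re_0+\fm^NF_x$. Take $m$ such that $G(m)$ is generated by finitely
many global sections, and let $e$ be a general section. We define $F'$ by
\eqref{eq:up}, with $L=\OO_{X'}(-m)$.

The image of $G_x$ in $F(x)$ is spanned by $e_0(x)$, so $e(x)\neq0$ by
Lemma \ref{lem:general}. Hence $e\equiv ue_0$ modulo $\fm^NF_x$, for a
unit $u$ of $R$. Write $e=(e',e'')$ in $R^f\oplus M_x$. For every
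$\lambda:M_x\to R$ we have $\lambda(e'')\equiv u\lambda(e_0)$ modulo
$\fm\fo$. By Nakayama's lemma, this gives $\fo(e'')=\fo$.

The coordinates of $e'$ lie in $\fm^N\subset\fo(e'')$, so there is a map
$\psi:M_x\to R^f$ with $\psi(e'')=e'$. The automorphism
$(v',v'')\mapsto(v'-\psi(v''),v'')$ of $F_x$ sends $e$ to $(0,e'')$.
Since $s^k\in\fo$, Lemma \ref{lem:up} yields:
\[
F'_x\cong R^f\oplus(M_x/Re'')\oplus R.
\]
Thus $\varphi_{F'}(x)\geq f+1$.

\begin{step}
Check the remaining conditions in \eqref{eq:keep} and
\eqref{eq:progress}.
\end{step}

Outside $\overline{\{x\}}$, the chosen sections of $G(m)$ generate
$F(m)$. So Lemma \ref{lem:unimodular} applies to $e$ on each of the sets:
\[
Y_j=\{y\in(D\cap X')\setminus\overline{\{x\}}\mid\varphi_F(y)=j\}.
\]
For $j\geq1$, we get $\delta(Y_j)-j<b$ from \eqref{eq:onD}. A point
$y\neq x$ of $D$ with $\delta(y)\geq b$ is not in $\overline{\{x\}}$.
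Hence either $\varphi_F(y)=0$, or $e$ is unimodular at $y$ and
$F'_y\cong F_y$. In both cases $\varphi_{F'}(y)\geq\varphi_F(y)$, and
\eqref{eq:progress} is proved.

Next, let $y\in D$ be a point with $\delta(y)\geq0$ at which $F$ is free.
Since $\varphi_F\leq f<r$ on $\overline{\{x\}}$, the point $y$ lies in
$Y_r$. By \eqref{eq:delta} we have $\delta(Y_r)-r<0$. So $e$ is
unimodular at $y$ and $F'_y$ is free. This shows
$\Sigma(F')\subset\Sigma(F)$.

Finally, as $x\in\Sigma(F)$, we have either $\eta=x$ or
$\eta\notin\overline{\{x\}}$. In the first case we know that
$e(\eta)\neq0$. In the second one $G_\eta=F_\eta$, and $e(\eta)\neq0$ by
Lemma \ref{lem:general}. Lemma \ref{lem:up} now gives
$\gamma_{F'}(\eta)=\gamma_F(\eta)$.
\end{proof}

\subsection{Removing the singularities}

Once there are enough free summands, we can perform an elementary
transformation in the opposite direction.

\begin{lem}\label{lem:down}
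Let $F$ be a model on $X'$ with $\varphi_F>\delta$ on $D\cap X'$, and let
$\eta\in\Sigma(F)$. Then there is a model $F'$ such that:
\[
\Sigma(F')\subset\Sigma(F),\qquad\gamma_{F'}(\eta)=\gamma_F(\eta)-1.
\]
\end{lem}

\begin{proof}
The sheaf $\EExt^1(F,\OO_{X'})$ is supported on $D$, so it is killed by
$s^k$ for some $k\geq1$. Set $H=\HHom(F,\OO_{kD})$, and take $m$ such
that $H(m)$ is generated by finitely many global sections. A general
section is a morphism:
\[
\beta:F\to\OO_{kD}(m).
\]

Let $Y_j=D\cap\{\varphi_F=j\}$, so that $\delta(Y_j)\leq j-1$. Cover
$Y_j$ by finitely many open sets on which $\OO_X(1)$ is trivial and $F$
has a summand $\OO^j$. On each of them, restriction to this summand maps
$H(m)$ onto $\OO_{kD}^j$, and $\beta$ is surjective wherever its image in
$\OO_{kD}^j$ does not vanish. By Lemma \ref{lem:general}, the map $\beta$
is surjective at all points with $\delta\geq0$. Removing from $X'$ the
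support of its cokernel, we obtain an exact sequence:
\begin{equation}\label{eq:down}
0\to F'\to F\xrightarrow{\beta}\OO_{kD}(m)\to0.
\end{equation}
The stalks of $F$ and $\OO_{kD}$ have projective dimension at most $1$,
so $F'$ is a model.

Let $y\in D$ be a point with $\delta(y)\geq0$, and set $R=\OO_{X,y}$. The
module $\Ext^1_R(R/s^k,R)$ is generated by the class of the sequence
$0\to R\to R\to R/s^k\to0$. This sequence also gives a connecting map:
\[
\partial:H_y=\Hom_R(F_y,R/s^k)\to\Ext^1_R(F_y,R),
\]
which is surjective because $s^k$ kills the target. Applying
$\Hom_R(-,R)$ to \eqref{eq:down}, and using $\Ext^2_R(R/s^k,R)=0$, we
get:
\begin{equation}\label{eq:ext}
\Ext^1_R(F'_y,R)\cong\Ext^1_R(F_y,R)/R\,\partial(\beta).
\end{equation}
By \eqref{eq:gamma}, this implies $\Sigma(F')\subset\Sigma(F)$.

Now take $y=\eta$. Since $\partial$ is surjective, Lemma
\ref{lem:general} allows us to assume that $\partial(\beta)$ has non-zero
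image in $\Ext^1_R(F_\eta,R)\otimes\kappa(\eta)$. Then \eqref{eq:ext}
gives $\gamma_{F'}(\eta)=\gamma_F(\eta)-1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Models exist by Lemma \ref{lem:model}. Since the space $\{\delta\geq0\}$
is noetherian, there is a minimal set $\Sigma$ among those of the form
$\Sigma(F)$.

Assume that $\Sigma$ is not empty, and let $\eta$ be the generic point of
one of its components. Among the models with $\Sigma(F)=\Sigma$, choose
one with $\gamma_F(\eta)$ minimal. Applying Proposition \ref{prop:free}
and then Lemma \ref{lem:down}, we obtain a model $F'$ with
$\Sigma(F')\subset\Sigma$ and $\gamma_{F'}(\eta)<\gamma_F(\eta)$. This
contradicts one of the two minimality assumptions.

So there is a model $F$, on some $X'$, with $\Sigma(F)=\emptyset$. Let
$Z$ be the union of $X\setminus X'$ and of the locus where $F$ is not
locally free. It is a closed subset of $D$ with $\delta(Z)<0$, that is
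$d(Z)\leq n-r-1$, and $F|_{X\setminus Z}$ is the required bundle.
\end{proof}

\section{Bundles which do not extend}\label{sec:sharp}

In this section we work over $\C$, and we show that Theorem
\ref{thm:main} cannot be improved in any rank $r\geq2$.

\begin{thm}\label{thm:sharp}
Let $2\leq r<n$ and $X=\p^{r+1}\times\p^{n-r-1}$. There are a divisor
$D\subset X$ and a vector bundle $E$ of rank $r$ on $X\setminus D$ with
the following property: if $Z\subset D$ is closed and $E$ extends to
$X\setminus Z$, then $Z$ is non-empty and $\dim(Z)\geq n-r-1$.
\end{thm}

The essential case is $n=r+1$, for which we need two lemmas. We identify
Chern classes on $\p^n$ with integers. The first lemma is a form of
Schwarzenberger's congruences, see \cite{schwarzenberger}.

\begin{lem}\label{lem:congruence}
Let $n\geq3$, let $p$ be a prime divisor of $n-1$, and let
$\xi\in K_0(\p^n)$. Then $c_n(\xi)$ is determined modulo $p$ by the
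residues of $c_1(\xi),\ldots,c_{n-1}(\xi)$ modulo $p$.
\end{lem}

\begin{proof}
The integers $\sigma_i=i!\ch_i$ are additive on $K_0(\p^n)$, and take the
value $a^i$ on $\OO(a)$. These line bundles generate $K_0(\p^n)$, so
Fermat's little theorem gives:
\[
\sigma_n(\xi)\equiv\sigma_{n-p+1}(\xi)\pmod p.
\]
By Newton's identities, both $\sigma_{n-p+1}$ and
$\sigma_n+(-1)^nn\,c_n$ are integral polynomials in
$c_1,\ldots,c_{n-1}$. The statement follows since $p$ does not divide
$n$.
\end{proof}

The second lemma is the construction of \cite{kollar}. We include the
argument because we need it for small primes.

\begin{lem}\label{lem:hypersurface}
For every prime $p$ and every $n\geq3$, there is a hypersurface
$D\subset\p^n$ all of whose subvarieties of positive dimension have
degree divisible by $p$.
\end{lem}

\begin{proof}
Let $q>n$ be a power of $p$. General forms $f_0,\ldots,f_n$ of degree $q$
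define a finite morphism $\nu:\p^{n-1}\to\p^n$, and we let $D$ be its
image.

Forms of degree $q$ take arbitrary values at $n+1$ given distinct points.
If these points have the same image under $\nu$, the square matrix of the
values of the $f_i$ has rank at most $1$, a condition of codimension
$n^2$. The points depend on $(n+1)(n-1)<n^2$ parameters. Hence all fibres
of $\nu$ have at most $n$ points.

An integral curve $C\subset D$ is therefore the image of an integral
curve $C'\subset\p^{n-1}$, by a map of degree $t\leq n$. We have
$t\deg(C)=q\deg(C')$ and $t<q$, so $p$ divides $\deg(C)$. For a
subvariety of higher dimension, cut it down to a curve by general
hyperplanes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Assume first $n=r+1$. Let $p$ be a prime divisor of $r$, and take
$D\subset\p^n$ as in Lemma \ref{lem:hypersurface}. Choose a closed point
$o\in D$. The $n$ linear forms which cut out $o$ give an exact sequence:
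\[
0\to\OO_{\p^n}\to\OO_{\p^n}(1)^n\to F\to0.
\]
The sheaf $F$ is locally free of rank $r$ away from $o$, and $c_n(F)=1$.
Let $E$ be its restriction to $U=\p^n\setminus D$.

Suppose that a vector bundle $V$ on $\p^n$ extends $E$. Then
$c_i(V)-c_i(F)$ vanishes in $\CH^i(U)$, so it is the class of a cycle of
dimension $n-i$ supported on $D$. For $i\leq n-1$ it is thus divisible by
$p$. Lemma \ref{lem:congruence} gives $c_n(V)\equiv1$ modulo $p$. This is
impossible, because $V$ has rank $n-1$.

For arbitrary $n$, pull back this example from $\p^{r+1}$ to $X$. If the
pull-back extends to $X\setminus Z$, then $Z$ meets every slice
$\p^{r+1}\times\{t\}$ by the previous case. So $Z$ surjects onto
$\p^{n-r-1}$.
\end{proof}

\section{Applications}\label{sec:apps}

We now draw some consequences of Theorem \ref{thm:main}, first for
families and then for open subsets of a fixed variety.

\subsection{Locally free limits}

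Langton's theorem \cite{langton} provides limits which are semistable but
in general singular. If one gives up semistability, the singularities can
be avoided, with no base change and no modification of the family.

\begin{corol}\label{cor:limits}
Let $A$ be a discrete valuation ring with infinite residue field and
fraction field $K$. Let $X$ be a regular scheme, flat and
quasi-projective over $A$. Then every vector bundle on $X_K$ of rank
greater than $\dim(X_K)$ extends to a vector bundle on $X$.
\end{corol}

\begin{proof}
By flatness, the special fibre is a Cartier divisor and
$d(X)=\dim(X_K)+1$. The condition on $K_0$ in Theorem \ref{thm:main}
holds because $X$ is regular.
\end{proof}

The ring $A$ may have mixed characteristic, and the special fibre may be
singular or non-reduced. For constant families we obtain the following
statement.

\begin{corol}
Let $Y$ be a smooth projective variety over an infinite field, and let
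$r>\dim(Y)$. Then the stack of vector bundles of rank $r$ on $Y$
satisfies the existence part of the valuative criterion for discrete
valuation rings, without extension of the ring. Moreover, a family of
such bundles parametrized by a smooth curve extends to a family
parametrized by any smooth compactification of the curve.
\end{corol}

\begin{proof}
A discrete valuation ring $A$ containing the ground field has infinite
residue field, and $Y_A$ is regular, so Corollary \ref{cor:limits}
applies. For the second statement, apply Theorem \ref{thm:main} to the
product of $Y$ with the compactified curve.
\end{proof}

\subsection{Open subsets from which bundles extend}

On a singular variety the condition on $K_0$ can always be achieved by
adding a direct summand.

\begin{corol}\label{cor:summand}
Let $U$ be the complement of an effective Cartier divisor in a
quasi-projective scheme $X$ over $A$. Then every vector bundle $E$ of
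constant rank on $U$ is a direct summand of the restriction of a vector
bundle on $X$. If $X$ is regular, the complementary summand can be taken
trivial, of rank at most $d(X)$.
\end{corol}

\begin{proof}
Take a surjection $\OO_U(-m)^N\to E$ with $N\geq d(X)$, and let $E'$ be
its kernel. The class of $E\oplus E'$ comes from $K_0(X)$, so this bundle
extends by Theorem \ref{thm:main}. If $X$ is regular, it is enough to add
a trivial bundle so as to reach rank $d(X)$.
\end{proof}

Finally, on a smooth variety these extension properties characterize the
complements of divisors.

\begin{thm}
Let $X$ be a smooth quasi-projective variety of dimension $n\geq3$ over
an infinite field, and let $U\subsetneq X$ be a dense open subset. The
following conditions are equivalent:
\begin{enumerate}[i)]
\item the complement $X\setminus U$ has pure codimension $1$;
\item every vector bundle of rank at least $n$ on $U$ extends to $X$;
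\item every vector bundle on $U$ is a direct summand of one which extends
to $X$.
\end{enumerate}
In particular, a bundle of rank at least $n$ on a smooth affine variety
of dimension $n$ extends to every smooth projective compactification.
\end{thm}

\begin{proof}
Theorem \ref{thm:main} shows that i) implies ii), and adding a trivial
bundle shows that ii) implies iii).

Assume iii), and suppose that $X\setminus U$ has a component of
codimension at least $2$. Pick a closed point $x$ lying on this component
and on no other one. Choose an exact sequence:
\[
0\to M\to P\to\OO_X\to\kappa(x)\to0,
\]
with $P$ a vector bundle. The sheaf $M$ is reflexive and locally free on
$U$, while $M_x$ has projective dimension $n-2>0$. By assumption $M|_U$
is a direct summand of $V|_U$, for a vector bundle $V$ on $X$. Let
$j:U\to X$ be the inclusion. Near $x$ the complement of $U$ has
codimension at least $2$, so there $M=j_*j^*M$ is a direct summand of
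$V=j_*j^*V$. Then $M_x$ is free, a contradiction. Hence iii) implies i).

The last statement follows because the complement of a dense affine open
subset of a smooth projective variety has pure codimension $1$.
\end{proof}

\end{document}
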